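\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\IC}{\mathbb C}
\newcommand{\IR}{\mathbb R}
\newcommand{\IP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ep}{\varepsilon}
\newcommand{\bY}{\mathbf Y}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bE}{\mathbf E}
\newcommand{\bA}{\mathbf\Phi}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spn}{span}

\begin{document}

\title[MUSIC without a grid]{The MUSIC Algorithm without a Grid: Finding Rank-One Objects in a Nearly Full Subspace}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The problem of finding rank-one matrices planted in an $R$-dimensional space of $m\times n$ matrices is treated by applying the MUSIC algorithm to a tensor power of the signal space. For generic objects the solution is unique up to $R=(m-1)(n-1)$, while the best previous polynomial-time guarantee known to us stops at about $mn/2$.

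In the noiseless case, recovery is shown to take polynomial time for $R\le(1-\gamma)(m-1)(n-1)$ and every fixed $\gamma>0$. A general criterion, stated only in terms of a Hilbert function, covers objects on an arbitrary irreducible variety.

In the noisy case, randomly perturbed objects are recovered for $R\le(1-\gamma)mn$ and large $m,n$, with an error linear in the noise and a polynomial constant. This supplies the stability analysis that was missing for the planted problem.

As a consequence, generic and smoothed tensors of every even order $2k\ge4$ in dimension $n$ are decomposed in polynomial time up to rank $(1-\gamma)n^k$, and symmetric ones up to rank $(1-\gamma)\binom{n+k-1}{k}$.
\end{abstract}

\maketitle

\section{Introduction}

MUSIC \cite{Sch} locates objects by a range test. Every possible object has a steering vector, and the objects present are those whose steering vectors lie in the range of the data matrix. Fannjiang \cite{Fan} made the test quantitative in two steps. First, the sensitivity to noise is expressed through one number, the distance of the false steering vectors from the signal space. Second, this number is bounded by restricted isometry constants, which involve a limited number of columns of a random matrix at a time.

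In imaging the test is run over a grid. No grid is available when the steering vectors are the rank-one $m\times n$ matrices, since they form a family of high dimension. Finding those that pass the test is then a computational problem, and it is the main step in several methods of tensor decomposition \cite{Car,DL,JLV}.

For generic objects, Johnston, Lovitz and Vijayaraghavan \cite{JLV} solved this problem in polynomial time when the signal space fills a quarter of the ambient space. Dastidar, Weicht and Wein \cite{DWW} raised the fraction to one half. Telen and Vannieuwenhoven \cite{TV} obtained every fraction below one, conditionally on a conjecture. These guarantees are for exact data. Kothari, Moitra and Wein \cite{KMW} point out that a robust analysis exists only when nothing is planted.

Our purpose is to reach every fraction below one, unconditionally and with noise, by applying the range test to a tensor power of the signal space. As in \cite{Fan}, the effect of noise is reduced to one number. A typical result is the following (Theorem \ref{thm3} and Corollary \ref{cor1}). Fix $\gamma>0$ and let $m,n\ge\lceil30/\gamma\rceil$. Suppose that the signal space has dimension
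\begin{equation}\label{flavor}
R\le(1-\gamma)mn
\end{equation}
and that the objects are arbitrary up to a random perturbation of size $\rho$. Then with high probability they are found in polynomial time, and the noise-to-object ratio is amplified by at most a fixed power of $mn/\rho$. The factor $1-\gamma$ cannot be removed, because every space of dimension above $(m-1)(n-1)+1$ contains infinitely many rank-one directions.

We begin with the model and the lifted range test.

\subsection{Objects in a subspace}\label{sec:model}

Let $\Omega\subset\IR^p$ be open and connected, and let $\phi:\Omega\to\IC^N$, $N\ge2$, be a real-analytic map whose values span $\IC^N$. These values are the \emph{steering vectors}. A complex parameter counts as two real ones. The main examples are:
\begin{itemize}
\item[(a)] rank-one tensors $a^1\otimes\cdots\otimes a^k$ with $k\ge2$, $a^j\in\IC^{n_j}$ and $N=n_1\cdots n_k$;
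\item[(b)] symmetric rank-one tensors, where $\phi(\theta)$ lists the $N=\binom{n+k-1}{k}$ monomials of degree $k\ge2$ in $\theta\in\IC^n$;
\item[(c)] $m\times n$ matrices $\sum_{l\le L}a_lb_l^T$ of rank at most $L$, with $N=mn$.
\end{itemize}
Any irreducible algebraic cone spanning $\IC^N$ is covered by taking a chart at a smooth point.

The \emph{objects} are $v_i=\phi(\theta_i)$, $1\le i\le s$. As in \cite{JLV} we also allow vectors $v_{s+1},\dots,v_R\in\IC^N$ with no structure, which we call \emph{clutter}. The data matrix is
\begin{equation}\label{data}
\bY^\ep=\bY+\bE,\qquad \bY=\bA\bZ,\qquad \bA=[v_1,\dots,v_R],\qquad\|\bE\|\le\ep,
\end{equation}
where the unknown matrix $\bZ$ has rank $R$. The signal space $U=\spn\{v_1,\dots,v_R\}$ is the range of $\bY$, and
\[
c=N-R
\]
is the dimension of the noise space. The task is to find the lines $\IC v_1,\dots,\IC v_s$.

We count arithmetic operations. As in \cite{KMW}, singular value and eigenvalue decompositions are treated as exact operations of polynomial cost. With noisy data, $R$ and $s$ are given.

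\subsection{MUSIC for lifted data}

Write $S^jW$ for the symmetric tensors in $W^{\otimes j}$, with the Frobenius norm. A form $F$ of degree $j$ on $\IC^N$ is identified with a symmetric tensor through $F(v)=\langle F,v^{\otimes j}\rangle$, where the pairing is bilinear. Then $\|FG\|\le\|F\|\|G\|$. Set
\[
X_j=\spn\{\phi(\theta)^{\otimes j}:\theta\in\Omega\},\qquad h(j)=\dim X_j .
\]
The annihilator $I_j$ of $X_j$ consists of the forms of degree $j$ with $F\circ\phi=0$, and it has codimension $h(j)$. These spaces depend only on the model and are assumed known.

The lifted range test of degree $D$ compares the two spaces
\begin{equation}\label{test}
K=\spn\{v_1^{\otimes D},\dots,v_s^{\otimes D}\}\ \subset\ X_D\cap S^DU .
\end{equation}
The right side is computable by linear algebra. If the two sides agree, an eigenvalue problem yields the objects. For $D=2$ this method goes back to Cardoso \cite{Car} and De Lathauwer \cite{DL}. Its known performance, which we quote only for comparison, is as follows.

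\begin{proposition}\cite{JLV,DWW}\label{prop1}
Consider generic rank-one $m\times n$ objects and generic clutter, with $m,n\to\infty$. The method with $D=2$ succeeds for $R\le(1/2-o(1))mn$ and fails for $R\ge(1/\sqrt2+o(1))mn$.
\end{proposition}

\begin{remark}
Higher degrees are therefore needed for (\ref{flavor}). Variants of higher degree have been proposed in \cite{DD,TV,GKT}, and the difficulty lies in their analysis. A space spanned by $R$ rank-one matrices depends on about $R(m+n)$ parameters, whereas a general subspace depends on $Rc$. Results about generic subspaces do not apply to it.
\end{remark}

\subsection{Outline}

The approach is this: \emph{a failure of equality in (\ref{test}) is witnessed by a monomial involving at most $d$ of the vectors, where $d$ is a constant. We freeze the other vectors and fill the noise space with independent copies of those involved. Counting dimensions produces an equation of the model in the dual coordinates. Since the copies and the originals are exchangeable, this equation excludes the witness with a probability that is not too small. Because only $d$ vectors are involved, the probability can then be raised nearly to one.}

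Section \ref{sec:sen} reduces the effect of noise to one number $\Gamma$. Section \ref{sec:ex} treats exact data, and Section \ref{sec:sm} bounds $\Gamma$ for perturbed objects. Section \ref{sec:opt} gives a sharper result for matrices. We compare with earlier work in Section \ref{sec:cmp}, turn to tensors in Section \ref{sec:ten} and conclude in Section \ref{sec:con}. The eigenvalue step is analyzed in Appendix \ref{app}.

\section{Sensitivity analysis}\label{sec:sen}

For noisy data the algorithm of degree $D\ge2$ has three steps.
\begin{enumerate}
\item Compute the orthogonal projection $\Pi^\ep$ onto the $R$ leading left singular vectors of $\bY^\ep$.
\item With $\Pi_X$ the orthogonal projection onto $X_D$, form
\[
H^\ep=(I-\Pi_X)+\bigl(I-(\Pi^\ep)^{\otimes D}\bigr)\quad\text{on }S^D\IC^N .
\]
Let the columns of $Q^\ep$ be orthonormal eigenvectors for its $s$ smallest eigenvalues, and let $K^\ep$ be their span.
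\item Draw standard Gaussian vectors $g,g'\in\IR^N$. Contract the first slot of each column of $Q^\ep$ with $g$ to obtain $Q^\ep_g$, and similarly $Q^\ep_{g'}$. For each eigenvector $z$ of $(Q^\ep_g)^\dagger Q^\ep_{g'}$, view $Q^\ep z$ as an $N\times N^{D-1}$ matrix and return its leading left singular vector.
\end{enumerate}
Step 3 is the usual simultaneous diagonalization \cite{LRA}.

Assume that $v_1,\dots,v_R$ are independent. The counterpart of the quantity $\Gamma_{\mathcal S}$ of \cite{Fan} is
\begin{equation}\label{Gamma}
\Gamma=\min\{\dist(w,X_D):\ w\in S^DU,\ w\perp K,\ \|w\|=1\},
\end{equation}
with $\Gamma=1$ if there is no such $w$. Equality holds in (\ref{test}) exactly when $\Gamma>0$. Let $\sigma_R$ be the $R$-th singular value of $\bY$.

\begin{lemma}\label{lem1}
If $\Gamma>0$, the orthogonal projections $P,P^\ep$ onto $K,K^\ep$ satisfy
\[
\|P^\ep-P\|\le\frac{20D\ep}{\Gamma^2\sigma_R}.
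\]
\end{lemma}

\begin{proof}
Let $\Pi$ and $H$ be the noiseless versions of $\Pi^\ep$ and $H^\ep$. Since $\bY$ has rank $R$, we have $\|(I-\Pi^\ep)\bY^\ep\|\le\ep$ and so $\|(I-\Pi^\ep)\bY\|\le2\ep$. The two projections have equal rank, hence
\begin{equation}\label{wedin}
\|\Pi^\ep-\Pi\|=\|(I-\Pi^\ep)\Pi\|\le2\ep/\sigma_R .
\end{equation}
Thus $e=\|H^\ep-H\|\le2D\ep/\sigma_R$.

The operator $H$ vanishes on $K$. Let $w\perp K$ be a unit symmetric tensor, and put $w'=\Pi^{\otimes D}w$, $a=\|w-w'\|$ and $b=\dist(w,X_D)$. Then $w'\in S^DU$ and $w'\perp K$, so
\[
\Gamma(1-a)\le\dist(w',X_D)\le a+b .
\]
It follows that $\Gamma\le2a+b$ and $w^*Hw=a^2+b^2\ge\Gamma^2/5$.

The $s$ smallest eigenvalues of $H^\ep$ lie in $[0,e]$. Every unit $w\in K^\ep$ therefore has $\|Hw\|\le2e$, which gives $\dist(w,K)\le10e/\Gamma^2$.
\end{proof}

Our one probabilistic tool is the Carbery--Wright inequality, combined with Chebyshev's inequality. The complex-valued case follows by considering real and imaginary parts.

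\begin{proposition}\cite{CW}\label{cw}
There is an absolute constant $C_0\ge1$ with the following property. Let $f$ be a complex-valued polynomial of degree at most $k$, $k\ge1$, in independent real Gaussian variables, and let $0<\beta<1$. With probability at least $1-\beta$,
\[
M_k(\beta)^{-1}\|f\|_{L^2}\le|f|\le M_k(\beta)\|f\|_{L^2},\qquad M_k(\beta)=(C_0k/\beta)^k .
\]
\end{proposition}

Let $\tau$ be the least singular value of the matrix with columns $v_i/\|v_i\|$, $i\le s$.

\begin{theorem}\label{thm1}
Suppose $\Gamma>0$ and $0<\delta<1$. For a suitable absolute constant $C$, put
\[
B=\Bigl(\frac N{\tau\delta}\Bigr)^C\frac{D}{\Gamma^2\sigma_R}.
\]
If $B\ep\le1$, then with probability at least $1-\delta$ over $g,g'$ the algorithm returns $s$ unit vectors which, up to order and phases, are within $B\ep$ of the vectors $v_i/\|v_i\|$, $i\le s$.
\end{theorem}

Given Lemma \ref{lem1}, this is a standard perturbation argument, written out in Appendix \ref{app}. The remaining work is to bound $\Gamma$ from below.

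\section{Exchangeability analysis}\label{sec:ex}

In this section $\ep=0$, and we assume that some integer $d\ge2$ satisfies
\begin{equation}\label{H}
h(d)<\binom{c+2}{d}.
\end{equation}
In particular $d\le c+2$ and $h(d)<\binom{c+d}{d}$. Let $\fa\subset\IC[x_1,\dots,x_R]$ be the ideal generated by the restrictions
\[
F(x_1v_1+\dots+x_Rv_R),\qquad F\in I_d .
\]

A matrix with real-analytic entries on a connected open set attains its maximal rank almost everywhere. Membership of a given monomial in $\fa$ is an equality between two such ranks. Hence it holds either for almost all parameters or for almost none. We call this the \emph{zero-one law}.

\begin{lemma}\label{lem2}
Suppose $s=R$. For almost every $(\theta_1,\dots,\theta_R)$, the ideal $\fa$ contains every product of $d$ distinct variables and every monomial $x_i^{d-1}x_j$ with $i\ne j$.
\end{lemma}

\begin{proof}
Draw the $\theta_i$ independently from one absolutely continuous law. By the zero-one law it suffices to show that each monomial belongs to $\fa$ with positive probability. A nonzero linear form is almost surely nonzero at a random steering vector, so $N$ independent draws almost surely form a basis.

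\emph{Distinct variables.} Let $T\subset\{1,\dots,R\}$ have $d$ elements. Draw $c$ more steering vectors $v_{R+1},\dots,v_N$. Let $y_1,\dots,y_N$ be the linear forms dual to $v_1,\dots,v_N$, and set $A=T\cup\{R+1,\dots,N\}$.

There are $\binom{c+d}{d}>h(d)$ products $\prod_{k\in S}y_k$ with $S\subset A$ and $|S|=d$. Some nonzero combination of them therefore lies in $I_d$. Call $S$ good if it has a nonzero coefficient in such a combination. Almost surely some $S$ is good. The vectors indexed by $A$ are exchangeable, so $T$ is good with positive probability.

On $U$ we have $y_k=x_k$ for $k\le R$ and $y_k=0$ for $k>R$. If $T$ is good, the combination thus restricts to a nonzero multiple of $\prod_{k\in T}x_k$.

\emph{The monomial $x_i^{d-1}x_j$.} Remove $v_i$ and complete the other $R-1$ vectors to a basis by $c+1$ new draws. Let $A$ consist of $j$ and the new indices, and let $y=(y_k)_{k\in A}$ be the corresponding forms in the dual basis. They are independent of $v_i$.

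By (\ref{H}), some nonzero combination of squarefree monomials of degree $d$ in $y$ vanishes on all steering vectors. Take a nonzero homogeneous combination $f$ of squarefree monomials with this property and of least degree $t$. Then $1\le t\le d$. Call $k\in A$ good if $y_k$ occurs in some such $f$. By exchangeability, $j$ is good with positive probability.

In that case $\partial_jf\ne0$, and by the minimality of $t$ the form $\partial_jf(y)$ does not vanish on all steering vectors. Hence $\partial_jf(y(v_i))\ne0$ almost surely. Now $y(\sum_kx_kv_k)=x_i\,y(v_i)+x_je_j$, and $f$ has degree one in $y_j$. The restriction of $f(y)$ to $U$ is therefore
\begin{equation}\label{taylor}
f(y(v_i))\,x_i^t+\partial_jf(y(v_i))\,x_i^{t-1}x_j .
\end{equation}
The first term is zero. Multiplying $f(y)$ by the $(d-t)$-th power of a linear form that restricts to $x_i$ gives the required element of $I_d$.
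\end{proof}

\begin{theorem}\label{thm2}
Suppose (\ref{H}) holds and $1\le s\le R$. For almost every choice of $\theta_1,\dots,\theta_s$ and $v_{s+1},\dots,v_R$, every steering vector in $U$ is a multiple of an object. Moreover, the lines $\IC v_1,\dots,\IC v_s$ can be computed from $U$ and $X_d$, with probability one, in $N^{\cO(d)}$ operations.
\end{theorem}

\begin{proof}
Put $D=d^2$ and define
\[
K_{d-1}=S^{d-1}U,\qquad K_d=X_d\cap S^dU,\qquad K_{k+1}=(K_k\otimes U)\cap S^{k+1}U\quad(k\ge d).
\]
Then $K_k$ is the annihilator of the degree $k$ part $\fa_k$ of $\fa$. It contains $v^{\otimes k}$ for every steering vector $v\in U$.

First let $s=R$. By Lemma \ref{lem2}, modulo $\fa_k$ the forms of degree $k$ are spanned by monomials in fewer than $d$ variables. If $k\ge D$, such a monomial has an exponent at least $d$, so it lies in $\fa$ unless it is a pure power. We obtain
\begin{equation}\label{span}
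\dim K_k\le(R(k+1))^{d-1},\qquad
\fa_k+\spn\{x_1^k,\dots,x_R^k\}=\IC[x]_k\quad(k\ge D).
\end{equation}

Now let $s$ be arbitrary. Both statements in (\ref{span}) are lower bounds on ranks. They hold at a point of the parameter space where the clutter consists of steering vectors, and hence almost everywhere.

Let $i>s$. The linear forms vanishing at all $v_k$, $k\ne i$, make up a space of dimension $c+1$. Since $\binom{c+d}{d}>h(d)$, some nonzero form $F$ of degree $d$ in them lies in $I_d$. It is chosen independently of $v_i$ and restricts to $F(v_i)x_i^d$. Thus $x_i^d\in\fa$ almost everywhere.

With (\ref{span}) this gives $\dim K_k\le s$ for $k\ge D$, and so
\begin{equation}\label{sat}
K_k=\spn\{v_1^{\otimes k},\dots,v_s^{\otimes k}\},\qquad k\ge D .
\end{equation}
Since the $v_i$ are independent, the only powers $v^{\otimes D}$ in this space are multiples of the $v_i^{\otimes D}$. This proves the first assertion.

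For the computation, store a basis of $K_k$ by its coordinates in $K_{k-1}\otimes U$. Then $K_{k+1}$ is the kernel of the map $K_k\otimes U\to K_{k-1}\otimes U\otimes U$ that antisymmetrizes the last two slots. By (\ref{span}), all matrices up to $k=D+1$ have size $N^{\cO(d)}$.

By (\ref{sat}), contraction with a vector $g$ is a map $K_{D+1}\to K_D$ that is diagonal in the bases of powers, with entries $g\cdot v_i$. For Gaussian $g,g'$ the ratios $(g'\cdot v_i)/(g\cdot v_i)$ are almost surely distinct. The eigenvectors of the resulting pencil are the rank-one elements $v_i^{\otimes D}\otimes v_i$ of $K_D\otimes U$, from which the $v_i$ are read off.
\end{proof}

\section{Perturbed objects: stable recovery}\label{sec:sm}

We now assume that the coordinates of $\phi$ are $N$ distinct monomials of degree at most $\kappa$ in $\theta\in\IC^p$, as in (a) and (b). After deleting unused variables, $p\le\kappa N$. Following the smoothed model of \cite{BCMV}, let
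\begin{equation}\label{smooth}
\theta_i=\theta_i^0+\rho g_i\quad(i\le s),\qquad v_i=v_i^0+\rho g_i\quad(i>s).
\end{equation}
Here the centers are arbitrary vectors with entries of modulus at most one, the $g_i$ are independent standard real Gaussian vectors, and $0<\rho\le1$. We assume, for some $d\ge2$, that
\begin{equation}\label{H'}
h(d)\le(c/d)^d .
\end{equation}
This forces $c\ge d$, and it implies (\ref{H}) because $\binom{c+2}{d}\ge((c+2)/d)^d$.

Fix $0<\delta<1$ and put $\Lambda=N/(\rho\delta)$. We write $a\lesssim b$ if $a\le\Lambda^Cb$ with $C$ depending only on $d$ and $\kappa$. Let $[f]$ denote the Euclidean norm of the coefficients of a polynomial $f$.

\begin{lemma}\label{lem3}
Let $u$ be one of the random vectors in (\ref{smooth}), and let $v$ be the corresponding column of $\bA$. Each of the following holds with probability at least $1-\delta/(100N)$:
\begin{itemize}
\item[(i)] $[f]\lesssim|f(u)|\lesssim[f]$, for a fixed polynomial $f$ of degree at most $\kappa d$;
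\item[(ii)] $|\ell(v)|\gtrsim\|\ell\|$, for a fixed linear form $\ell$;
\item[(iii)] $\|v\|\lesssim1$.
\end{itemize}
Moreover, every form $F$ of degree $t$ satisfies
\begin{equation}\label{near}
\dist(F,I_t)\le[F\circ\phi].
\end{equation}
\end{lemma}

\begin{proof}
Consider the substitution $u=u^0+\rho g$ and the change from monomials in $g$ to orthonormal Hermite polynomials. These linear maps and their inverses have size $\lesssim1$ and entries $\lesssim1$. Hence $[f]\lesssim\|f(u)\|_{L^2}\lesssim[f]$, and Proposition \ref{cw} gives (i). Statement (ii) follows since $[\ell\circ\phi]=[\ell]=\|\ell\|$. Statement (iii) is Markov's inequality.

For (\ref{near}), lift each monomial of $F\circ\phi$ to one monomial of degree $t$ on $\IC^N$. This gives a form $F'$ with $F-F'\in I_t$ and $\|F'\|\le[F']=[F\circ\phi]$.
\end{proof}

The next lemma replaces the zero-one law.

\begin{lemma}\label{lem4}
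Let $q=f_1/f_2$, where $f_1\ge0$ and $f_2>0$ are polynomials of degree at most $k$ in independent Gaussian variables. If $q\le b$ with probability at least $\alpha$, then with probability at least $1-2\beta$,
\[
q\le b\,M_k(\alpha/3)^2M_k(\beta)^2 .
\]
\end{lemma}

\begin{proof}
At some point we have $q\le b$ while both polynomials satisfy the bounds of Proposition \ref{cw} with parameter $\alpha/3$. Hence $\|f_1\|_{L^2}\le bM_k(\alpha/3)^2\|f_2\|_{L^2}$. Apply the proposition again with parameter $\beta$.
\end{proof}

Call a monomial $x^\lambda$ of degree $d$ a \emph{witness} if it has one of the forms
\[
\prod_{k\in T}x_k\quad(|T|=d),\qquad x_i^{d-1}x_j\quad(i\le s,\ j\ne i),\qquad x_i^d\quad(i>s).
\]
In each case let $T$ be the set of indices occurring in it. Let $\mathcal F_T$ be the space of forms of degree $d$ in the linear forms that vanish at all $v_k$, $k\notin T$. For $0<\eta<1$ define the restricted constant
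\begin{equation}\label{q}
q_\lambda=\min_{F\in\mathcal F_T}\Bigl\{\eta^2\|F\|^2+\dist(F,I_d)^2+\Bigl[F\Bigl(\sum_{k\in T}x_kv_k\Bigr)-x^\lambda\Bigr]^2\Bigr\}.
\end{equation}
These constants resemble the restricted isometry constants in \cite{Fan} in singling out a few columns at a time.

\begin{lemma}\label{lem5}
For each fixed $\eta$, with probability at least $1-\delta/4$, all witnesses satisfy $q_\lambda\lesssim\eta^{2/d}$. The implied exponent does not depend on $\eta$.
\end{lemma}

\begin{proof}
Fix a witness and condition on the $v_k$, $k\notin T$, which are almost surely linearly independent. We first show that
\begin{equation}\label{weak}
q_\lambda\lesssim\eta^{2/d}\quad\text{with probability at least }N^{-d}/4 .
\end{equation}

In the first two cases we complete the frozen vectors to a basis by random vectors $u_k$, $k\in A$, each of which is an original or an independent copy of one. Let $y_k$, $k\in A$, be the corresponding dual forms. They vanish at the frozen vectors, and $1/\|y_k\|$ is the distance from $u_k$ to the span of the other basis vectors. By Lemma \ref{lem3}, the event
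\[
\mathcal E:\qquad\|u_k\|\lesssim1\ \text{ and }\ \|y_k\|\lesssim1\quad\text{for all }k\in A
\]
has probability at least $1/2$. We use the same thresholds for all $k$, so that $\mathcal E$ is invariant under permutations of $A$. On $\mathcal E$ we also have $\|y_k\|\ge1/\|u_k\|\gtrsim1$.

\emph{Case 1: $x^\lambda=\prod_{k\in T}x_k$.} Divide $A$, of size $c+d$, into $d$ blocks of size greater than $c/d$. The block of $k\in T$ holds $v_k$ and independent copies of it. By (\ref{H'}), there are more than $h(d)$ products of $d$ forms $y_l$ with one factor from each block.

Call such a product good if it has coefficient one in a combination of these products that lies in $I_d$ and has all coefficients of modulus at most one. Some product is always good. Permutations within the blocks preserve the law and act transitively on the products. So with probability at least $N^{-d}/2$, the event $\mathcal E$ holds and the product belonging to the originals is good. The combination $F$ then restricts to $x^\lambda$ and has $\|F\|\lesssim1$. Hence $q_\lambda\lesssim\eta^2$.

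\emph{Case 2: $x^\lambda=x_i^{d-1}x_j$.} Let $A$ index $v_j$ and $c+1$ independent copies of it. Call $k\in A$ good if, for some $1\le t\le d$, there is a combination $f$ of squarefree monomials of degree $t$ with coefficients of modulus at most one such that
\begin{equation}\label{good}
[f(y)\circ\phi]\le\eta^{t/d},\qquad[\partial_kf(y)\circ\phi]\ge\eta^{(t-1)/d}.
\end{equation}

Some index is always good. Indeed, by (\ref{H}) there is such a combination $f_d$ of degree $d$ with $f_d(y)\circ\phi=0$ and with coefficient one at some monomial $y_{k_1}\cdots y_{k_d}$. Put $f_{t-1}=\partial_{k_t}f_t$, so that $f_0=1$. The least $t\ge1$ with $[f_t(y)\circ\phi]\le\eta^{t/d}$ gives (\ref{good}) with $k=k_t$.

By exchangeability, $\mathcal E$ holds and $j$ is good with probability at least $1/(2N)$. On this event fix $f$ and $t$ as in (\ref{good}), and fix $l\in A\setminus\{j\}$. All of this is independent of $v_i$. By Lemma \ref{lem3}, with probability at least $1/2$ over $v_i$,
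\[
|f(y(v_i))|\lesssim\eta^{t/d},\qquad|\partial_jf(y(v_i))|\gtrsim\eta^{(t-1)/d},\qquad|y_l(v_i)|\gtrsim1 .
\]
Take
\[
F=\frac{f(y)\,y_l^{d-t}}{\partial_jf(y(v_i))\,y_l(v_i)^{d-t}}\in\mathcal F_T .
\]
Then $\eta\|F\|\lesssim\eta^{1-(t-1)/d}\le\eta^{1/d}$. By (\ref{near}) and (\ref{good}), $\dist(F,I_d)\lesssim\eta^{1/d}$. By (\ref{taylor}), $F$ restricts to $x_i^{d-1}x_j+ax_i^d$ with $|a|\lesssim\eta^{1/d}$. Hence $q_\lambda\lesssim\eta^{2/d}$.

\emph{Case 3: $x^\lambda=x_i^d$ with $i>s$.} Since $\dim\mathcal F_T=\binom{c+d}{d}>h(d)$, there is a unit form $F\in\mathcal F_T\cap I_d$. By Lemma \ref{lem3}(i), $|F(v_i)|\gtrsim1$ with probability at least $1/2$. The form $F/F(v_i)$ gives $q_\lambda\lesssim\eta^2$. This completes the proof of (\ref{weak}).

To raise the probability, observe that $\eta^2\|F\|^2+\dist(F,I_d)^2$ is a positive definite Hermitian form on $\mathcal F_T$ which depends only on the frozen vectors. Choose an orthonormal basis for it. In this basis let $G$ be the matrix that sends $F$ to the coefficients of $F(\sum_{k\in T}x_kv_k)$. Solving the least squares problem (\ref{q}) gives
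\[
q_\lambda=\bigl((I+GG^*)^{-1}\bigr)_{\lambda\lambda}.
\]
The matrix $G$ has at most $\binom{2d-1}{d}\le4^d$ rows. Its entries are polynomials of degree at most $\kappa d$ in the $g_k$, $k\in T$. By Cramer's rule, $q_\lambda$ is a ratio of positive polynomials of degree at most $2\kappa d4^d$, \emph{a bound independent of $N$}. Apply Lemma \ref{lem4} with $\alpha=N^{-d}/4$ and $\beta=\delta N^{-d}/8$, and sum the failure probabilities over the at most $N^d$ witnesses.
\end{proof}

We can now state the stability criterion.

\begin{theorem}\label{thm3}
Assume (\ref{smooth}) and (\ref{H'}), and let $D=d^2$. There is a constant $C=C(d,\kappa)$ such that, with probability at least $1-\delta/2$,
\begin{equation}\label{gap}
\Gamma\ge\Lambda^{-C},\qquad\sigma_{\min}(\bA)\ge\Lambda^{-C},\qquad\|\bA\|\le\Lambda^C .
\end{equation}
Suppose further that the $R$-th singular value of $\bZ$ is at least $\zeta$ and that $\ep/\zeta\le\Lambda^{-C}$. The matrices $\bZ$ and $\bE$ may depend on $\bA$. Then with probability at least $1-\delta$ the algorithm of Section \ref{sec:sen} recovers the vectors $v_i/\|v_i\|$, $i\le s$, up to order and phases, with error at most
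\[
\Lambda^C\ep/\zeta .
\]
After its first step it uses $N^{\cO(d^2)}$ operations.
\end{theorem}

\begin{proof}
By Lemma \ref{lem3}, with probability at least $1-\delta/50$, every column of $\bA$ has norm $\lesssim1$ and distance $\gtrsim1$ from the span of the others. This gives the last two bounds in (\ref{gap}). It also gives linear forms $\xi_1,\dots,\xi_R$ with $\xi_k(v_l)=\delta_{kl}$ and $\|\xi_k\|\lesssim1$. Assume in addition the conclusion of Lemma \ref{lem5}.

Let $w\in S^DU$ be a unit tensor with $\dist(w,X_D)\le\eta$, and expand
\begin{equation}\label{expand}
w=\sum_{k_1,\dots,k_D}\langle\xi_{k_1}\cdots\xi_{k_D},w\rangle\,v_{k_1}\otimes\cdots\otimes v_{k_D}.
\end{equation}
A monomial $x^\mu$ of degree $d^2$ either involves $d$ distinct variables or has an exponent at least $d$. So unless it equals $x_i^D$ with $i\le s$, it is divisible by a witness $x^\lambda$.

Let $F$ attain the minimum in (\ref{q}). Its restriction to $U$ is $x^\lambda+r(x)$ with $[r]\le\sqrt{q_\lambda}$. The form $F-\xi^\lambda-r(\xi)$ vanishes on $U$, so its multiples annihilate $w$. Hence
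\[
\langle\xi^\mu,w\rangle=\langle F\xi^{\mu-\lambda},w\rangle-\langle r(\xi)\xi^{\mu-\lambda},w\rangle .
\]
Let $F_0$ be the orthogonal projection of $F$ onto $I_d$. Then $F_0\xi^{\mu-\lambda}$ annihilates $X_D$, and therefore
\[
|\langle\xi^\mu,w\rangle|\lesssim\eta\|F_0\|+\|F-F_0\|+[r]\le3\sqrt{q_\lambda}\lesssim\eta^{1/d}.
\]
By (\ref{expand}), $\dist(w,K)\le\Lambda^{C_1}\eta^{1/d}$, where $C_1$ does not depend on $\eta$.

Choose $\eta=\Lambda^{-d(C_1+1)}$ at the outset. Then $\dist(w,K)<1$, so $w$ is not orthogonal to $K$. This proves $\Gamma\ge\eta$. Finally, $\tau\gtrsim1$ and $\sigma_R\gtrsim\zeta$, and Theorem \ref{thm1} applies with $\delta/2$ in place of $\delta$.
\end{proof}

\begin{corollary}\label{cor1}
Let $0<\gamma<1$ and $R\le(1-\gamma)N$. Condition (\ref{H'}) holds with $d=\lceil30/\gamma\rceil$ in model (a) if all $n_j\ge d$, and in model (b) if $n\ge kd$. Theorems \ref{thm2} and \ref{thm3} then apply. In model (c) it holds with $d=\lceil30L^2/\gamma\rceil$ if $m,n\ge d$, and Theorem \ref{thm2} applies.
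\end{corollary}

\begin{proof}
The number $h(d)$ is the dimension of the span of the products of $d$ coordinates of $\phi$. It equals $\prod_j\binom{n_j+d-1}{d}$ in (a) and $\binom{n+kd-1}{kd}$ in (b). Use $\binom{n+t-1}{t}\le(2en/t)^t$ for $n\ge t$, and $N\ge(n/k)^k$ in (b). Since $k\ge2$ and $d>2e$, both cases give
\[
d\,h(d)^{1/d}\le d(2e/d)^kN\le4e^2N/d\le\gamma N\le c .
\]
In (c) we have $h(d)\le\binom{Lm+d-1}{d}\binom{Ln+d-1}{d}$, and the same estimate holds with an extra factor $L^2$.
\end{proof}

\section{Rank-one matrices: optimal degree}\label{sec:opt}

For exact data and objects $v_i=a_i\otimes b_i\in\IC^m\otimes\IC^n$ with $m,n\ge2$, it is enough to lift one factor, as in \cite{TV}. Set
\[
L_k=(S^k\IC^m\otimes\IC^n)\cap\bigl((\IC^m)^{\otimes(k-1)}\otimes U\bigr).
\]
This is the annihilator of the bidegree $(k,1)$ part of the ideal generated by the $c$ bilinear forms vanishing on $U$. It contains the tensors $a_i^{\otimes k}\otimes b_i$, $i\le s$.

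We start with the extreme case $k\ge n$, which is a standard Koszul computation (cf.\ \cite{TV}).

\begin{lemma}\label{lem6}
For $0\le s\le r=(m-1)(n-1)$ there is an $r$-dimensional space $U$ containing $s$ independent rank-one matrices such that $\dim L_k=s$ for all $k\ge n$.
\end{lemma}

\begin{proof}
The Segre variety $\IP^{m-1}\times\IP^{n-1}$ has codimension $r$. By Bertini's theorem and the general position theorem \cite[Ch.~III, \S1]{ACGH}, a general $\IP^r$ meets it in at least $r+1$ reduced points, any $r+1$ of which are independent. Let $\IP(U)$ be a general hyperplane of this $\IP^r$ through $s$ of the points. It meets the Segre variety in a reduced scheme $Z$ of length $s$.

Consider the Koszul complex on $\IP^{m-1}\times\IP^{n-1}$ of the $m+n-1$ equations of $U$, twisted by $\cO(k,1)$. Its homology is supported on the finite set $Z$. Its hypercohomology in degree zero is therefore $H^0(\cO_Z)$, of dimension $s$.

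The $j$-th term of the complex is a sum of copies of $\cO(k-j,1-j)$. For $j=0,1$ it has only $H^0$. For $2\le j\le n$ it has no cohomology. For $j>n$ we have $k-j\ge-(m-1)$, so it has at most $H^{n-1}$, which lies in total degree $n-1-j\le-2$. The hypercohomology in degree zero is thus the cokernel of
\[
H^0(\cO(k-1,0))^{m+n-1}\to H^0(\cO(k,1)),
\]
and this cokernel is dual to $L_k$.
\end{proof}

\begin{theorem}\label{thm4}
Let $d\ge2$ and
\begin{equation}\label{sharp}
s\le R\le(m-1)\bigl(n-\lceil n/d\rceil\bigr).
\end{equation}
For almost all objects and clutter, $L_k=\spn\{a_i^{\otimes k}\otimes b_i:i\le s\}$ for $k=d,d+1$, and the objects are recovered in $(m^dn)^{\cO(1)}$ operations. In particular, $d=\lceil1/\gamma\rceil$ suffices whenever $R\le(1-\gamma)(m-1)(n-1)$ with $0<\gamma<1$.
\end{theorem}

\begin{proof}
Split $\IC^n$ into $\lceil n/d\rceil$ blocks $B_j$ of dimensions $n_j\le d$. Apply Lemma \ref{lem6} in each $\IC^m\otimes B_j$, taking the zero space if $n_j=1$, and distribute the $s$ objects among the blocks. The direct sum of these spaces has dimension $(m-1)(n-\lceil n/d\rceil)$.

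The definition of $L_k$ respects direct sums in the second factor, so this space has $\dim L_k=s$ for $k\ge d$. The same holds for any $R$-dimensional subspace of it that contains the objects.

For independent $v_1,\dots,v_R$, the space $L_k$ is isomorphic to the kernel of a linear map on $S^{k-1}\IC^m\otimes\IC^R$ whose entries are polynomial in the parameters. One example thus gives $\dim L_k=s$ almost everywhere. Since the $a_i$ are pairwise nonparallel almost everywhere, two random contractions $L_{d+1}\to L_d$ yield the objects as in Theorem \ref{thm2}. The last assertion follows from $\lceil n/d\rceil-1\le(n-1)/d$.
\end{proof}

\begin{remark}\label{rmk2}
Counting equations gives
\[
\dim L_d\ge\binom{m+d-2}{d-1}\bigl(R-(m-1)(n-n/d)\bigr).
\]
Hence (\ref{sharp}) is the exact range in which $\dim L_d=s$, provided that $d$ divides $n$ and $\binom{m+d-2}{d-1}>mn$.
\end{remark}

\section{Comparison with earlier methods}\label{sec:cmp}

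For generic rank-one matrices, Theorem \ref{thm4} replaces the fractions $1/4$ of \cite{JLV} and $1/2$ of \cite{DWW} by $1-\gamma$. It also makes unconditional the polynomial running time that Telen and Vannieuwenhoven \cite{TV} derive from their conjectured regularity formula. We do not prove that formula for all parameters; Remark \ref{rmk2} describes a range in which our bound is exact.

The theorem of \cite{JLV} for general varieties works in the degree of the defining equations. Theorem \ref{thm2} allows any degree and makes no assumption on these equations. In model (b) it bounds the degree at which the test succeeds, for which an exact formula is conjectured in \cite{GKT}.

When nothing is planted, the inequality $h(d)<\binom{c+d}{d}$ is the hypothesis of the Eakin--Sathaye theorem \cite{ES}, which gives $X_d\cap S^dU=0$ for a generic subspace $U$. Hierarchies of this kind are used in \cite{DJL} to certify that a subspace avoids a variety. Theorem \ref{thm2} shows that almost the same inequality suffices for the special subspaces that contain planted points.

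With noise, smoothed guarantees were known for the unplanted problem \cite{BESV} and for symmetric tensors of even order whose rank is a small fixed fraction of $N$ \cite{MSS,BCPV}. Theorem \ref{thm3} covers the planted problem, with clutter, at every fraction below one.

Two recent results concern a different regime. Sivan \cite{Siv} decomposes tensors in polynomial time under the conditions of Kruskal and of Lovitz and Petrov, with no genericity assumption. For an $m\times n\times R$ tensor of rank $R$ these conditions force $R\le m+n-2$. The method of \cite{KMW} reaches rank $(2-\gamma)n$ for generic $n\times n\times n$ tensors, and we do not improve that bound.

\section{Tensor decomposition}\label{sec:ten}

An $m\times n\times\ell$ tensor $\sum_{i\le R}a_i\otimes b_i\otimes z_i$ with independent $z_i$ is already of the form (\ref{data}). By Theorem \ref{thm4}, for generic $a_i,b_i$ it is decomposed in polynomial time up to rank
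\[
\min\{\ell,\ (1-\gamma)(m-1)(n-1)\}.
\]
Tensors of even order are brought to the form (\ref{data}) by the square flattening.

\begin{corollary}\label{cor2}
Fix $k\ge2$ and $0<\gamma<1$, and let $n\ge k\lceil30/\gamma\rceil$. Consider a tensor of order $2k$ over $\IC^n$ of the form
\[
\sum_{i\le R}a_i^1\otimes\cdots\otimes a_i^{2k}\quad(N=n^k)\qquad\text{or}\qquad\sum_{i\le R}a_i^{\otimes2k}\quad\Bigl(N=\tbinom{n+k-1}{k}\Bigr),
\]
with $R\le(1-\gamma)N$.
\begin{itemize}
\item[(i)] For almost all factors, the $R$ terms are computed in $N^{\cO(1/\gamma)}$ operations.
\item[(ii)] There is a constant $C=C(k,\gamma)$ for which the following holds. Suppose the factors are perturbed as in (\ref{smooth}) and the tensor is known up to an arbitrary error of Frobenius norm $\ep\le\Lambda^{-C}$. Then with probability at least $1-\delta$ all terms are computed within $\Lambda^C\ep$, in $N^{\cO(1/\gamma^2)}$ operations.
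\end{itemize}
\end{corollary}

\begin{proof}
Arrange the entries as the $N\times N$ matrix $\bY=\sum_i\phi(\theta_i)\phi(\theta_i')^T$. In the first case $\phi$ is model (a), and $\theta_i,\theta_i'$ are the first and last $k$ factors. In the second case $\phi$ is model (b), and $\theta_i=\theta_i'=a_i$. This is (\ref{data}) with $s=R$, and $\bZ$ has rank $R$ almost everywhere. Corollary \ref{cor1} gives the columns of $\bA$ up to scale, and a linear system gives the terms. This proves (i).

For (ii), Lemma \ref{lem3} shows that $\zeta\gtrsim1$ and $\|\bZ\|\lesssim1$ with probability at least $1-\delta/50$. Rescale so that $\bY=\bA_1\bZ_1$, where $\bA_1$ has unit columns. Theorem \ref{thm3}, applied with $\delta/2$, gives a matrix $\hat\bA$ with $\|\hat\bA-\bA_1\|\lesssim\ep$ after order and phases are matched. For $C$ large, $\hat\bA$ has full column rank and $\|\hat\bA^\dagger\|\lesssim1$. Then
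\[
\hat\bA^\dagger\bY^\ep-\bZ_1=\hat\bA^\dagger\bigl((\bA_1-\hat\bA)\bZ_1+\bE\bigr)
\]
has norm $\lesssim\ep$. The $i$-th term is approximated by the product of the $i$-th column of $\hat\bA$ and the $i$-th row of $\hat\bA^\dagger\bY^\ep$.
\end{proof}

\begin{remark}
Once $R\ge N$, the range of the square flattening is generically all of $\IC^N$. The rank bounds of Corollary \ref{cor2} are therefore optimal, up to the factor $1-\gamma$, among methods that apply a range test to it.
\end{remark}

\section{Conclusion}\label{sec:con}

For rank-one objects, the MUSIC range test can be carried out in polynomial time as long as the noise space keeps a fixed positive fraction of the dimensions. For exact data this follows from one inequality for the Hilbert function of the model (Theorem \ref{thm2}). For perturbed objects a slightly stronger inequality gives polynomial stability (Theorem \ref{thm3}). For matrices the degree of the one-sided test is determined almost exactly (Theorem \ref{thm4}).

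The exponent of the running time grows as $\gamma$ decreases, and our proof of Theorem \ref{thm3} gives a stability exponent that is exponential in $d$. We do not know whether either dependence is necessary.

\appendix
\section{Proof of Theorem \ref{thm1}}\label{app}

Normalize $\|v_i\|=1$ and put $\Delta=\|P^\ep-P\|$. Call a quantity \emph{controlled} if it is at most an absolute power of $N/(\tau\delta)$. By Lemma \ref{lem1} it suffices to bound the error by a controlled multiple of $\Delta$, assuming that a suitable controlled multiple of $\Delta$ is at most one.

Let $W_j=[v_1^{\otimes j},\dots,v_s^{\otimes j}]$. Its Gram matrix is an entrywise power of that of $W_1$, which has unit diagonal. By the Schur product theorem, the singular values of $W_j$ lie in $[\tau,\sqrt s]$ for $j\ge1$.

Put $Q=PQ^\ep$. Then $\|Q-Q^\ep\|\le\Delta\le1/2$, so $Q=W_DV$ with $\|V\|\le1/\tau$ and $\|V^{-1}\|\le2\sqrt s$. Contracting gives $Q_g=W_{D-1}\operatorname{diag}(g\cdot v_i)V$, and hence
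\[
Q_{g'}=Q_gS,\qquad S=V^{-1}\operatorname{diag}(\lambda_i)V,\qquad\lambda_i=\frac{g'\cdot v_i}{g\cdot v_i}.
\]
The polynomial $g\cdot v_i$ has $L^2$ norm one. The numerator of $\lambda_i-\lambda_j$, $i\ne j$, has $L^2$ norm $\|v_iv_j^T-v_jv_i^T\|_F\ge\tau$. By Proposition \ref{cw}, with probability at least $1-\delta$ the quantities
\[
\|g\|,\quad\|g'\|,\quad|g\cdot v_i|^{-1},\quad|\lambda_i-\lambda_j|^{-1}
\]
are all controlled. Then $Q_g^\ep$ has full column rank, and $\|(Q_g^\ep)^\dagger\|$ and $\|S\|$ are controlled.

The matrix $S^\ep=(Q^\ep_g)^\dagger Q^\ep_{g'}$ satisfies
\[
S^\ep-S=(Q^\ep_g)^\dagger\bigl((Q^\ep_{g'}-Q_{g'})-(Q^\ep_g-Q_g)S\bigr).
\]
Thus $VS^\ep V^{-1}=\operatorname{diag}(\lambda_i)+E'$, where $\|E'\|$ is at most a controlled multiple of $\Delta$. We may assume $\|E'\|<\omega/4$, where $\omega=\min_{i\ne j}|\lambda_i-\lambda_j|$.

By the Bauer--Fike theorem and continuity, exactly one eigenvalue $\lambda_i'$ lies within $\|E'\|$ of each $\lambda_i$. Its unit eigenvector $z'$ satisfies $\|\operatorname{diag}_j(\lambda_j-\lambda_i')z'\|\le\|E'\|$. The part of $z'$ outside coordinate $i$ therefore has norm at most $2\|E'\|/\omega$.

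The corresponding eigenvector of $S^\ep$ is $V^{-1}z'$. Up to a phase, $Q^\ep V^{-1}z'$ is within a controlled multiple of $\Delta$ of $v_i^{\otimes D}$. The latter is a rank-one $N\times N^{D-1}$ matrix of norm one, so the argument for (\ref{wedin}) gives the required bound on the leading left singular vector. \qed

\end{document}
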